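\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\G}{\mathcal G}
\newcommand{\bT}{\mathbf T}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Embedded affine spaces]{Embedded affine spaces are complete intersections}
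\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, the kernel of a surjection from a polynomial ring in $d$ variables to a polynomial ring in $m$ variables is generated by $d-m$ elements. More generally, we show that Mohan Kumar's complete intersection theorem for smooth subvarieties of affine space over a perfect field remains true when Krull dimension is replaced by $\A^1$-cohomological dimension.

These results come from obstruction theory for the motivic sphere $\A^n\sm 0$. The infinite loop space structure on its $(2n-4)$-truncation gives an abelian group containing an obstruction to lifting a conormal basis to a system of equations. We show that the obstruction is complete in a metastable range, by proving that a smooth affine subvariety and its henselian neighborhood have the same cohomology in positive degrees.
\end{abstract}

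\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

A closed embedding of one affine space in another can be far from linear, and little is known about its equations. The embedding problem of Abhyankar and Sathaye asks whether, in characteristic zero, the ideal of such an embedding is generated by part of a system of coordinates. This is true for lines in the plane \cite{AM,Suz} and when the codimension is large \cite{Kal,Sri}. A more basic question, which makes sense in every characteristic, is whether the number of equations is the expected one.

\begin{question}\label{q:main}
Let $k$ be a field and let $I$ be the kernel of a surjective $k$-algebra homomorphism $k[x_1,\dots,x_d]\to k[y_1,\dots,y_m]$. Is $I$ generated by $d-m$ elements?
\end{question}

We refer to \cite{DG} and \cite[Section 3]{Das} for this question. The conormal module $I/I^2$ is projective over $k[y_1,\dots,y_m]$, and therefore free of rank $d-m$. So Question~\ref{q:main} is a case of Murthy's problem of comparing the numbers of generators of $I$ and of $I/I^2$. The main tool for that problem has been the following result.

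\begin{thm}[{\cite[Theorem 5]{MK}}]\label{thm:MK}
Let $I$ be an ideal in a polynomial ring $A$ over a field. If $I/I^2$ is generated by $n$ elements and $\dim A/I\leq n-2$, then $I$ is generated by $n$ elements.
\end{thm}

\begin{rmk}
Theorem~\ref{thm:MK} answers Question~\ref{q:main} when $d\geq 2m+2$, and the case $d-m\leq 2$ is classical. Das \cite{Das} treats $d=2m+1$ over $\overline{\mathbb F}_p$, and points out that planes in $\A^5$ remain open over other algebraically closed fields. A positive answer over infinite fields of characteristic not $2$ would have followed from results announced in \cite{Fas,Man}, but these were retracted in the errata to those papers. We know of no further published cases.
\end{rmk}

The bound in Theorem~\ref{thm:MK} involves Krull dimension, and makes no use of the fact that $\A^m$ is contractible. We exploit contractibility and answer Question~\ref{q:main} in all dimensions.

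\begin{thm}\label{thm:main}
The answer to Question~\ref{q:main} is yes, for every field $k$ and all $d$ and $m$.

More generally, let $R$ be a regular noetherian ring containing a field, and let $I$ be the kernel of a surjective $R$-algebra homomorphism $R[x_1,\dots,x_d]\to R[y_1,\dots,y_m]$. If $I/I^2$ is free, then $I$ is generated by $d-m$ elements.
\end{thm}

From now on the base field $k$ is perfect. Following \cite{AFicm}, a smooth $k$-scheme $Z$ has \emph{$\A^1$-cohomological dimension} $\cd(Z)\leq e$ if $H^i(Z,M)=0$ for all $i>e$ and all strictly $\A^1$-invariant sheaves $M$. We define $\cd(X,Z)$ in the same way using relative cohomology. One has $\cd(Z)\leq\dim Z$, while $\cd(\A^m)=0$ for every $m$.

Let $Z\subset X$ be a smooth closed subscheme of pure codimension $n$ in a smooth affine scheme, with ideal $I$. A \emph{framing} of $Z$ is a basis of $I/I^2$. A framing \emph{lifts} if it is the image of $n$ elements which generate $I$.

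\begin{thm}\label{thm:cd}
Let $Z\subset\A^d$ be a smooth closed subscheme of pure codimension $n\geq3$. If $\cd(Z)\leq n-2$, then every framing of $Z$ lifts. In particular, $Z$ is a complete intersection if its normal bundle is trivial.
\end{thm}

\begin{cor}\label{cor:examples}
Let $Z$ be either $\Gm^a\times\A^b$ or an $\A^1$-contractible smooth affine variety. Then the image of every closed embedding $Z\to\A^d$ is a complete intersection.
\end{cor}

The corollary applies, for example, to the Koras--Russell threefolds of the first kind \cite{DF}. All of the above results follow from one statement about an obstruction group.

\begin{thm}[The obstruction to lifting a framing]\label{thm:obstruction}
Let $Z$ be a smooth closed subscheme of pure codimension $n\geq3$ in a smooth affine scheme $X$. There is an abelian group $\G(X,Z)$, and a class $\lambda(\omega)\in\G(X,Z)$ for each framing $\omega$ of $Z$, such that:
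\begin{enumerate}
\item[(i)] if $\omega$ lifts, then $\lambda(\omega)=0$;
\item[(ii)] if $\cd(X,Z)\leq 2n-3$ and $\lambda(\omega)=0$, then $\omega$ lifts;
\item[(iii)] if $\cd(X,Z)\leq n-1$, then $\G(X,Z)=0$, and so every framing lifts; and
\item[(iv)] if $X=\A^d$ and $\cd(Z)\leq 2n-4$, then $\G(X,Z)$ is in bijection with the set $\Um_n(\cO(Z))/E_n(\cO(Z))$ of elementary orbits of unimodular rows on $Z$.
\end{enumerate}
\end{thm}

\begin{rmk}
The bound in Theorem~\ref{thm:cd} is sharp for the lifting of framings; see Example~\ref{ex:sharp}. Our results concern the number of equations only. They do not decide whether an embedding can be made linear by an automorphism.
\end{rmk}

\subsection{Methods}\label{subsec:methods}

In \cite{Opie}, Opie observes that a family of pointed spaces with homotopy in degrees $[a,2a-2]$ is canonically a family of infinite loop spaces. She uses this to put abelian group structures on sets of vector bundles of fixed rank, recovering a construction of Horrocks. To define the group in Theorem~\ref{thm:obstruction}, we apply the same principle to a family indexed by the Nisnevich site, namely the truncated motivic sphere $\tau_{\leq 2n-4}(\A^n\sm0)$.

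Equations for $Z$ on a neighborhood $U$ define a map $f\colon U\sm Z\to\A^n\sm 0$. After truncation $f$ becomes a class in a cohomology theory, and its coboundary is the obstruction $\lambda(\omega)$. The scheme $U\sm Z$ is usually too large for the truncation to be harmless. What matters, however, is only the cohomological dimension of the pair $(X\sm Z,U\sm Z)$, which by excision is that of $(X,U)$.

Two further results are needed. The first lets us replace $U$ by $Z$, and is a substitute for a tubular neighborhood theorem.

\begin{thm}\label{thm:tubular}
Let $Z$ be a smooth closed subscheme of a smooth affine scheme $X$, and let $M$ be a strictly $\A^1$-invariant sheaf. The restriction map
\[\colim_U H^i(U,M)\longrightarrow H^i(Z,M),\]
where $U$ runs over the affine Nisnevich neighborhoods of $Z$ in $X$, is surjective for $i=0$ and bijective for $i\geq1$.
\end{thm}

The second turns a solution up to homotopy into equations.

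\begin{prop}\label{prop:patching}
Let $X$, $Z$ and $n$ be as in Theorem~\ref{thm:obstruction}. Let $U$ be an affine Nisnevich neighborhood of $Z$, and let $f\in\cO(U)^n$ generate $I\cO(U)$. If the $\A^1$-homotopy class of $f\colon U\sm Z\to\A^n\sm0$ extends to $X\sm Z$, then the framing defined by $f$ lifts.
\end{prop}

\subsection{Paper outline}

Section~\ref{sec:background} collects the results that we quote and constructs the groups $\G(X,Z)$. Section~\ref{sec:tubular} proves Theorem~\ref{thm:tubular}, and Section~\ref{sec:patching} proves Proposition~\ref{prop:patching}. These two sections are independent of each other. Section~\ref{sec:ci} combines them to prove Theorem~\ref{thm:obstruction}, deduces the remaining results, and ends with some questions.

\subsection{Acknowledgements}

Several ideas used here come from earlier work. Group structures in the metastable range go back to Borsuk. They were introduced for unimodular rows by van der Kallen \cite{vdK}, and used in motivic homotopy theory by Asok and Fasel \cite{AFeuler}. The use of motivic homotopy theory to lift generators of $I/I^2$ is due to Fasel \cite{Fas}. Theorem~\ref{thm:obstruction} is an algebraic counterpart of the results of Forster and Ramspott on complete intersections in Stein spaces \cite{FR}.

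The proof of Theorem~\ref{thm:tubular} borrows from Quillen's patching argument \cite{Qui} and from Gromov's composition of sprays \cite{Gro}. Rigidity for smooth affine henselian pairs with torsion coefficients has been studied by Druzhinin \cite{Dru}. Our statement has no torsion hypothesis, and excludes degree zero instead.

\subsection{Conventions}
\begin{itemize}
\item ``Smooth'' means smooth, separated and of finite type over $k$.
\item A \emph{neighborhood} of a closed subscheme $Z$ of an affine scheme $X$ is an affine \'etale $X$-scheme $U$ such that $U\times_XZ\to Z$ is an isomorphism. We regard $Z$ as a closed subscheme of $U$. The neighborhoods of $Z$ form a cofiltered category, and to \emph{shrink} $U$ is to replace it by a neighborhood mapping to it.
\item We write $V(s)$ for the zero scheme of a function $s$ on $X$, and $X_s$ for its complement.
\item A \emph{space} is a Nisnevich sheaf of spaces on smooth schemes. For a space $\mathcal Y$ and a smooth scheme $V$, we write $[V,\mathcal Y]=\pi_0\mathcal Y(V)$.
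\item Cohomology is Nisnevich cohomology. A sheaf of abelian groups $M$ is \emph{strictly $\A^1$-invariant} if $H^i(V,M)\to H^i(V\times\A^1,M)$ is bijective for all $i$ and all smooth $V$. The letter $M$ always denotes such a sheaf.
\item Given a morphism $W\to V$ of smooth schemes, $V/W$ is the homotopy cofiber of $W_+\to V_+$, and $H^i(V,W;M)$ is its reduced cohomology.
\item Matrices act on rows from the right, and $E_n$ denotes the elementary subgroup of $\GL_n$.
\end{itemize}

\section{Background and set-up}\label{sec:background}

This section has three parts. Section~\ref{subsec:nbhd} records elementary facts about neighborhoods. Section~\ref{subsec:motivic} states what we need from motivic homotopy theory, and Section~\ref{subsec:group} defines the obstruction group.

\subsection{Neighborhoods}\label{subsec:nbhd}

\begin{lem}\label{lem:nbhd}
Let $Z$ be a closed subscheme of an affine $k$-scheme $X$.
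\begin{enumerate}
\item[(a)] If an affine \'etale $X$-scheme $U$ has a section over $Z$, then some principal open subset of $U$ containing this section is a neighborhood of $Z$.
\item[(b)] Let $e\colon Y\to Y'$ be \'etale and separated. If $g,g'\colon X\to Y$ satisfy $eg=eg'$, then their equalizer is an open and closed subscheme of $X$.
\item[(c)] If $Y$ is smooth and affine, then every morphism $Z\to Y$ extends to a neighborhood of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) the section is open and closed in $U\times_XZ$, and we invert a lift of the corresponding idempotent. Part (b) holds because the diagonal of $e$ is open and closed. Part (c) is \cite[Tag 07M7]{Stacks}.
\end{proof}

The next lemma lets us approach a closed subscheme one divisor at a time.

\begin{lem}\label{lem:two_step}
Let $X=\Spec A$, let $J\subset A$ be an ideal, and let $s\in A$. Let $U$ be a neighborhood of $V(J,s)$ in $X$. There exist a neighborhood $W$ of $V(J)$ in $X$, a neighborhood $W'$ of $V(s)$ in $W$, and an $X$-morphism $W'\to U$.
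\end{lem}

\begin{proof}
Let $A^h$ be the henselization of $A$ along $J$. The ring $A^h/s$ is henselian along the image of $J$, with quotient $A/(J,s)$. So the section of $U$ over $V(J,s)$ extends to an $X$-morphism $\Spec A^h/s\to U$. By finite presentation, this morphism is defined on $V(s)\subset W$ for some neighborhood $W$ of $V(J)$. Now apply Lemma~\ref{lem:nbhd}(a) to $U\times_XW\to W$.
\end{proof}

\subsection{The motivic sphere}\label{subsec:motivic}

Fix $n\geq3$, and let $\cS$ be the $\A^1$-localization of $\A^n\sm0$, pointed by $(1,0,\dots,0)$. Thus $[V,\cS]$ is the set of $\A^1$-homotopy classes of maps $V\to\A^n\sm0$. We use the following results. Over finite fields, Morel's theorems rely on \cite{HK}.
\begin{enumerate}
\item[(F1)] The Zariski and Nisnevich cohomology of $M$ agree on smooth schemes \cite[Corollary 5.43]{Mor}. In particular, a class of positive degree vanishes on the members of some Zariski open cover.
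\item[(F2)] The space $\cS$ is $(n-2)$-connected, and its homotopy sheaves $\pi_i\cS$ are strictly $\A^1$-invariant \cite[Chapters 5 and 6]{Mor}.
\item[(F3)] Each map $\tau_{\leq i}\cS\to\tau_{\leq i-1}\cS$ is the homotopy fiber of a map from $\tau_{\leq i-1}\cS$ to $K(\pi_i\cS,i+1)$. If $\dim V\leq d$, then $[V,\cS]\to[V,\tau_{\leq d}\cS]$ is bijective \cite[Appendix B]{Mor}.
\item[(F4)] If $V$ is smooth and affine, then $\cS(V)$ is weakly equivalent, by the natural map, to the simplicial set whose $p$-simplices are the unimodular rows of length $n$ on $V\times\Delta^p$, where $\Delta^p\cong\A^p$ is the algebraic simplex \cite[Section 4.2]{AHW2}.
\item[(F5)] If $V$ is smooth and affine, then every vector bundle on $V\times\A^1$ is pulled back from $V$ \cite{Lin}.
\item[(F6)] If $V$ is smooth and affine, then $\GL_n(\cO(V)[t])=E_n(\cO(V)[t])\GL_n(\cO(V))$ \cite{Vor}.
\end{enumerate}

An \emph{isotopy} on $V$ is a matrix $\varepsilon\in\GL_n(\cO(V)[t])$ with $\varepsilon(0)=1$. If $V$ is smooth and affine, then (F6) shows that $\varepsilon(1)$ is elementary. Given a morphism $a\colon V\to\A^n\sm0$, the row $a\varepsilon(t)$ defines a path in $\cS(V)$ from $a$ to $a\varepsilon(1)$.

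\begin{lem}\label{lem:paths}
Let $V$ be smooth and affine, and let $a$ be a unimodular row of length $n$ on $V$. Homotopies of paths are understood to fix the endpoints.
\begin{enumerate}
\item[(a)] If $\varepsilon_1$ and $\varepsilon_2$ are isotopies, then the path $a\varepsilon_1(t)$ followed by the path $a\varepsilon_1(1)\varepsilon_2(t)$ is homotopic to $a\varepsilon_1(t)\varepsilon_2(t)$.
\item[(b)] Every path in $\cS(V)$ from $a$ to another unimodular row is homotopic to $a\varepsilon(t)$ for some isotopy $\varepsilon$.
\item[(c)] We have $[V,\cS]=\Um_n(\cO(V))/E_n(\cO(V))$.
\end{enumerate}
\end{lem}

\begin{proof}
The row $a\varepsilon_1(t)\varepsilon_2(u)$ on $V\times\A^2$ is a $2$-simplex whose faces lie over the lines $u=0$, $t=1$ and $t=u$. This proves (a). Taking $\varepsilon_2=\varepsilon_1^{-1}$, we see that the reverse of a path given by an isotopy is again given by an isotopy, up to homotopy.

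By (F4), a path as in (b) is homotopic to a concatenation of $1$-simplices and their reverses. So it suffices to treat a $1$-simplex $a(t)$. Put $B=\cO(V)$. By (F5), the kernel of $a(t)\colon B[t]^n\to B[t]$ is isomorphic to $P[t]$ for a projective $B$-module $P$. Hence there is an isomorphism $\alpha(t)\colon B[t]^n\to P[t]\oplus B[t]$ whose second component is $a(t)$. The isotopy $\varepsilon(t)=\alpha(0)^{-1}\alpha(t)$ satisfies $a(t)=a(0)\varepsilon(t)$.

Part (c) follows from (b), (F4) and (F6), since every elementary matrix is the endpoint of an isotopy.
\end{proof}

\subsection{The group structure on the truncated sphere}\label{subsec:group}

The following is the sheaf-theoretic form of the principle from \cite{Opie} recalled in Section~\ref{subsec:methods}.

\begin{prop}\label{prop:loop}
There is a Nisnevich sheaf of spectra $\bT$ with $\Omega^\infty\bT\simeq\tau_{\leq2n-4}\cS$. Its homotopy sheaves are $\pi_i\cS$ for $n-1\leq i\leq 2n-4$, and zero in all other degrees.
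\end{prop}

\begin{proof}
Let $\bT=\tau_{\leq 2n-4}\Sigma^\infty\cS$, where suspension and truncation are taken in Nisnevich sheaves, without further $\A^1$-localization. The stalks of $\cS$ are $(n-2)$-connected by (F2). By the Freudenthal suspension theorem, their homotopy groups are stable in degrees at most $2n-4$. So the natural map $\tau_{\leq 2n-4}\cS\to\Omega^\infty\bT$ is an equivalence on stalks, and hence an equivalence.
\end{proof}

\begin{defn}\label{defn:h}
For a morphism $W\to V$ of smooth schemes, let $h^j(V,W)$ be the abelian group of homotopy classes of maps $\Sigma^\infty(V/W)\to\Sigma^j\bT$, and let $h^j(V)=h^j(V,\emptyset)$. For $X$ and $Z$ as in Theorem~\ref{thm:obstruction}, set
\[\G(X,Z):=h^1(X,Z).\]
\end{defn}

The groups $h^j$ have long exact sequences for pairs and triples, and
\[h^0(V)=[V,\tau_{\leq 2n-4}\cS].\]
The Postnikov tower of $\bT$ is finite. It builds $h^j(V,W)$, through finitely many natural long exact sequences, from the groups
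\begin{equation}\label{eq:layers}
H^{j+i}(V,W;\pi_i\cS),\qquad n-1\leq i\leq 2n-4.
\end{equation}
In particular $h^j(V,W)$ vanishes when these groups do, and $h^*$ is $\A^1$-invariant.

If $U$ is a neighborhood of $Z$ in $X$, then $X$ is the homotopy pushout of $U$ and $X\sm Z$ along $U\sm Z$. This gives the excision equivalence
\begin{equation}\label{eq:excision}
(X\sm Z)/(U\sm Z)\simeq X/U.
\end{equation}

\section{The cohomology of a neighborhood}\label{sec:tubular}

In this section we prove Theorem~\ref{thm:tubular}. It follows from a statement about pairs of nearby maps.

\begin{prop}\label{prop:rigidity}
Let $V$ and $Y$ be smooth and affine, and let $c\in H^i(Y,M)$ with $i\geq1$. Suppose that $g_0,g_1\colon V\to Y$ agree on a closed subscheme $V_0$. Then $g_0^*c$ and $g_1^*c$ agree on some neighborhood of $V_0$.
\end{prop}

The difficulty is that a homotopy from $g_0$ to $g_1$ exists only on a neighborhood of $V_0\times\A^1$, which need not be a product with $\A^1$. This causes no trouble for classes with suitable supports, as we show in Section~\ref{subsec:one_step}. In Section~\ref{subsec:chain} we pass from $g_0$ to $g_1$ in finitely many steps of this kind.

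\subsection{Maps which agree along a divisor}\label{subsec:one_step}

\begin{lem}\label{lem:one_step}
Let $V$ and $Y$ be smooth and affine, and let $e\colon Y\to\A^N$ be \'etale. Let $r\in\cO(Y)$, and let $c\in H^i(Y,M)$ vanish on $Y_r$. Suppose that $g,g'\colon V\to Y$ agree on a closed subscheme $V_0$, and that
\[eg'-eg\in\rho^2\cO(V)^N,\qquad\text{where }\rho=r\circ g.\]
Then $g^*c$ and $g'^*c$ agree on some neighborhood of $V_0$.
\end{lem}

\begin{proof}
Let $D=V(\rho^2)$, a closed subscheme of $V$. We first shrink $V$ around $V_0$ twice. The maps $eg$ and $eg'$ agree on $D$. By Lemma~\ref{lem:nbhd}(b), the equalizer of $g|_D$ and $g'|_D$ is open and closed in $D$, and it contains $D\cap V_0$. So we may assume that $g=g'$ on $D$.

It follows that $r\circ g'=\rho(1+\rho\gamma)$ for some $\gamma\in\cO(V)$. Since $g=g'$ on $V_0$, the function $\rho^2\gamma$ vanishes on $V_0$. Hence $\rho\gamma$ vanishes at every point of $V_0$, and we may assume that $1+\rho\gamma$ is a unit. Now $g^{-1}V(r)$ and $g'^{-1}V(r)$ are both equal to $D$ as sets.

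Consider the straight line homotopy
\[V\times\A^1\longrightarrow\A^N,\qquad (x,t)\longmapsto eg(x)+t\bigl(eg'(x)-eg(x)\bigr),\]
and let $\Omega\to V\times\A^1$ be the pullback of $e$ along it. The homotopy is constant on $D\times\A^1$, so $g$ defines a section of $\Omega$ over $D\times\A^1$. By Lemma~\ref{lem:nbhd}(a), we may replace $\Omega$ by an open subset which is a neighborhood of $D\times\A^1$.

Let $\Phi\colon\Omega\to Y$ be the projection. It agrees with $g$ modulo $\rho^2$, so $r\circ\Phi=\rho(1+\rho\gamma')$ for some $\gamma'\in\cO(\Omega)$. After inverting $1+\rho\gamma'$, which is a unit along $D\times\A^1$, we have $\Phi^{-1}V(r)=D\times\A^1$ as sets.

By hypothesis, $c$ is the image of a class $\tilde c\in H^i_{V(r)}(Y,M)$. Excision gives
\[\Phi^*\tilde c\in H^i_{D\times\A^1}(\Omega,M)\cong H^i_{D\times\A^1}(V\times\A^1,M).\]
Cohomology with supports is $\A^1$-invariant, by the five lemma. So the restrictions of this class to $t=0$ and $t=1$ are equal in $H^i_D(V,M)$.

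The fiber $\Omega_0$ over $t=0$ is a neighborhood of $D$ in $V$. On $\Omega_0$, the maps $\Phi$ and $g$ lift the same map to $\A^N$, and they agree on $D$. They therefore agree on an open set containing $D$, and by excision the restriction to $t=0$ is $g^*\tilde c$. In the same way, the restriction to $t=1$ is $g'^*\tilde c$. Thus $g^*\tilde c=g'^*\tilde c$, and we forget supports.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tubular}}\label{subsec:chain}

\begin{proof}[Proof of Proposition~\ref{prop:rigidity}]
Embed $Y$ in $\A^N$. By Lemma~\ref{lem:nbhd}(c), some neighborhood $Y'$ of $Y$ in $\A^N$ retracts onto $Y$. Replacing $Y$ by $Y'$ and $c$ by its pullback, we may assume that there is an \'etale morphism $e\colon Y\to\A^N$.

Since $i\geq1$, (F1) provides functions $r_1,\dots,r_q$ generating the unit ideal of $\cO(Y)$ such that $c$ vanishes on each $Y_{r_j}$. Choose $\beta_1,\dots,\beta_q\in\cO(V)$ with
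\begin{equation}\label{eq:partition}
\sum_{j=1}^q\beta_j\,(r_j\circ g_0)^2=1.
\end{equation}
Let $I_0$ be the ideal of $V_0$. The entries of the vector $\xi=eg_1-eg_0$ lie in $I_0$.

Let $\theta$ be the coordinate on $\A^1$. Starting from $V\times\A^1$ and $u_0=g_0$, we successively adjoin maps $u_1,\dots,u_q$ to $Y$ satisfying
\begin{equation}\label{eq:steps}
eu_j=eu_{j-1}+\theta\,\beta_j\,(r_j\circ u_{j-1})^2\,\xi.
\end{equation}
Each step is a base change of $e$, so the result is an affine \'etale scheme $V_1$ over $V\times\A^1$. Because $\xi$ vanishes on $V_0$, setting $u_j=g_0$ for all $j$ defines a section over $V_0\times\A^1$. By Lemma~\ref{lem:nbhd}(a), we may assume that $V_1$ is a neighborhood of $V_0\times\A^1$.

Consider the function
\[G=\theta\sum_{j=1}^q\beta_j\,(r_j\circ u_{j-1})^2\in\cO(V_1).\]
Summing \eqref{eq:steps} gives $eu_q=eg_0+G\xi$. By \eqref{eq:partition} we have $G\equiv\theta$ modulo $I_0\cO(V_1)$. The derivation $\partial/\partial\theta$ extends to $V_1$ and is $\cO(V)$-linear, so $\partial G/\partial\theta\equiv1$ modulo $I_0\cO(V_1)$.

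Let $V'$ be the subscheme of $V_1$ on which $G=1$ and $\partial G/\partial\theta$ is invertible. It is affine and \'etale over $V$, and the preimage of $V_0$ in it is $V_0\times\{1\}$. So $V'$ is a neighborhood of $V_0$ in $V$.

On $V'$ we have $eu_q=eg_1$, and $u_q=g_1$ on $V_0$. By Lemma~\ref{lem:nbhd}(b), we may shrink $V'$ so that $u_q=g_1$. All the maps $u_j$ agree on $V_0$, and \eqref{eq:steps} shows that Lemma~\ref{lem:one_step} applies to each pair $u_{j-1},u_j$ with $r=r_j$. After shrinking $V'$ a further $q$ times, we obtain
\[g_0^*c=u_0^*c=u_1^*c=\dots=u_q^*c=g_1^*c.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tubular}]
By Lemma~\ref{lem:nbhd}(c), every sufficiently small neighborhood $U$ admits a retraction $p\colon U\to Z$. This gives surjectivity in all degrees. Now let $i\geq1$ and $c\in H^i(U,M)$. The identity of $U$ and the composite $U\to Z\to U$ agree on $Z$. By Proposition~\ref{prop:rigidity}, we have $c=p^*(c|_Z)$ on a smaller neighborhood. This gives injectivity.
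\end{proof}

We will use the theorem in the following relative form.

\begin{cor}\label{cor:relative}
With $U$ running over the neighborhoods of $Z$ in $X$, the maps
\[\colim_UH^i(X,U;M)\to H^i(X,Z;M)\qquad\text{and}\qquad\colim_Uh^1(X,U)\to h^1(X,Z)\]
are bijective, the first for all $i\geq2$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:tubular} and the long exact sequence of the pair $(U,Z)$ show that $\colim_UH^i(U,Z;M)=0$ for $i\geq1$. By \eqref{eq:layers}, also $\colim_Uh^j(U,Z)=0$ for $j\geq0$. Both claims now follow from the long exact sequence of the triple $Z\to U\to X$.
\end{proof}

\section{From homotopy classes to equations}\label{sec:patching}

We now prove Proposition~\ref{prop:patching}. The scheme $X\sm Z$ is not affine, so (F4) does not apply to it directly. Instead we enlarge the domain of our equations across one divisor at a time, keeping track of their homotopy class.

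Throughout this section $X$, $Z$, $U$ and $f$ are as in Proposition~\ref{prop:patching}. We fix a class $b\in[X\sm Z,\cS]$ whose restriction to $U\sm Z$ is the class of $f$.

\begin{defn}
Let $W$ be a neighborhood of $Z$ in $X$. A row $F\in\cO(W)^n$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] its entries generate $I\cO(W)$;
\item[(b)] its class in $[W\sm Z,\cS]$ is the restriction of $b$; and
\item[(c)] the framings defined by $F$ and $f$ differ by an element of $E_n(\cO(Z))$.
\end{enumerate}
\end{defn}

The row $f$ is admissible, and admissibility is preserved when we shrink $W$.

\subsection{Gluing along one divisor}

\begin{lem}\label{lem:glue}
Let $W$ be a neighborhood of $Z$ in $X$, let $s\in I$, and let $W'$ be a neighborhood of $V(s)$ in $W$. If there is an admissible row on $W'$, then there is one on $W$.
\end{lem}

\begin{proof}
Let $F'$ be admissible on $W'$. Since $s\in I$, the affine scheme $W_s$ is contained in $W\sm Z$. Nisnevich descent gives a homotopy pullback
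\begin{equation}\label{eq:MV}
\cS(W\sm Z)\simeq\cS(W'\sm Z)\times_{\cS(W'_s)}\cS(W_s).
\end{equation}
By (F4) and admissibility, the restriction of $b$ is represented by a triple $(F',v,\pi)$. Here $v$ is a unimodular row on $W_s$, and $\pi$ is a path from $F'$ to $v$ in $\cS(W'_s)$. By Lemma~\ref{lem:paths}(b), we may assume that $\pi=F'\varepsilon(t)$ for an isotopy $\varepsilon$ on $W'_s$.

Use $\varepsilon$ to glue the trivial bundles of rank $n$ on $W'\times\A^1$ and $W_s\times\A^1$. The resulting bundle on $W\times\A^1$ is trivial at $t=0$, and hence trivial by (F5). Therefore
\[\varepsilon=\varepsilon'\varepsilon'',\qquad\varepsilon'\in\GL_n(\cO(W')[t]),\quad\varepsilon''\in\GL_n(\cO(W_s)[t]).\]
The matrices $\varepsilon'(0)$ and $\varepsilon''(0)^{-1}$ agree on $W'_s$, so they come from a matrix $\delta\in\GL_n(\cO(W))$. Replacing $\varepsilon'$ by $\varepsilon'\delta^{-1}$ and $\varepsilon''$ by $\delta\varepsilon''$, we may assume that both factors are isotopies.

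The row $F'\varepsilon'(1)$ on $W'$ and the row $v\,\varepsilon''(1)^{-1}$ on $W_s$ agree on $W'_s$. They glue to a row $F$ on $W$, which we claim is admissible. Condition (a) can be checked on $W'$ and $W_s$, where it is clear. Condition (c) holds because $Z\subset W'$ and $\varepsilon'(1)$ is elementary.

For condition (b), note that $F'\varepsilon'(t)$ is a path from $F'$ to $F$ in $\cS(W'\sm Z)$, and that $F\varepsilon''(t)$ is a path from $F$ to $v$ in $\cS(W_s)$. By Lemma~\ref{lem:paths}(a), their concatenation in $\cS(W'_s)$ is homotopic to $F'\varepsilon'(t)\varepsilon''(t)=\pi$. Hence $(F',v,\pi)$ and $(F,F,\mathrm{const})$ lie in the same component of \eqref{eq:MV}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:patching}}

Choose generators $s_1,\dots,s_q$ of $I$ and put $X_{(j)}=V(s_1,\dots,s_j)$, so that $X_{(0)}=X$ and $X_{(q)}=Z$. We show by descending induction on $j$ that some neighborhood of $X_{(j)}$ carries an admissible row. For $j=q$ we take $f$.

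Suppose that a neighborhood $U_j$ of $X_{(j)}$ carries an admissible row, where $j\geq1$. Lemma~\ref{lem:two_step} gives a neighborhood $W$ of $X_{(j-1)}$ and a neighborhood $W'$ of $V(s_j)$ in $W$ which maps to $U_j$. So $W'$ carries an admissible row. By Lemma~\ref{lem:glue}, so does $W$.

The only neighborhood of $X_{(0)}$ is $X$ itself. We thus obtain $n$ generators of $I$ whose framing differs from that of $f$ by an element of $E_n(\cO(Z))$. Since $E_n(\cO(X))\to E_n(\cO(Z))$ is surjective, we can change these generators so that the two framings are equal.\qed

\section{Complete intersections}\label{sec:ci}

In Section~\ref{subsec:class} we define the class $\lambda(\omega)$ and prove Theorem~\ref{thm:obstruction}. We apply this to subvarieties of affine space in Section~\ref{subsec:affine}, and prove Theorem~\ref{thm:main} in Section~\ref{subsec:main}.

\subsection{Proof of Theorem~\ref{thm:obstruction}}\label{subsec:class}

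\begin{const}\label{const:lambda}
Let $\omega$ be a framing of $Z$. By Nakayama's lemma, there are a neighborhood $U$ and a row $f\in\cO(U)^n$ which reduces to $\omega$ and generates $I\cO(U)$. The map $f\colon U\sm Z\to\A^n\sm0$ defines a class $[f]\in h^0(U\sm Z)$. By \eqref{eq:excision}, we have an exact sequence of abelian groups
\begin{equation}\label{eq:exact}
h^0(X\sm Z)\longrightarrow h^0(U\sm Z)\xrightarrow{\ \partial\ }h^1(X,U).
\end{equation}
We define $\lambda(\omega)$ to be the image of $\partial[f]$ under $h^1(X,U)\to h^1(X,Z)=\G(X,Z)$.
\end{const}

\begin{lem}
The class $\lambda(\omega)$ does not depend on $U$ or $f$.
\end{lem}

\begin{proof}
The construction is compatible with shrinking $U$, so it is enough to compare two rows $f$ and $f'$ on the same neighborhood. The row $f+t(f'-f)$ reduces to $\omega$ on $Z\times\A^1$. It therefore generates the ideal of $Z\times\A^1$ on a principal open subset of $U\times\A^1$ containing $Z\times\A^1$. Construction~\ref{const:lambda} then gives a class in $h^1(X\times\A^1,Z\times\A^1)$. Its restrictions to $t=0$ and $t=1$ are the classes defined by $f$ and $f'$, and they are equal by $\A^1$-invariance.
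\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
(i) If $\omega$ lifts, we may take $U=X$, and then $h^1(X,U)=0$.

(ii) Suppose that $\lambda(\omega)=0$. By Corollary~\ref{cor:relative}, we may shrink $U$ so that $\partial[f]=0$. By \eqref{eq:exact} and Proposition~\ref{prop:loop}, the composite of $f$ with $\cS\to\tau_{\leq 2n-4}\cS$ extends to $X\sm Z$ up to homotopy.

We now climb the Postnikov tower. Let $i\geq 2n-3$, and suppose that we are given a map $X\sm Z\to\tau_{\leq i-1}\cS$ together with a homotopy from its restriction to the truncation of $f$. By (F3), the obstruction to lifting these data to $\tau_{\leq i}\cS$ lies in
\[H^{i+1}(X\sm Z,U\sm Z;\pi_i\cS)\cong H^{i+1}(X,U;\pi_i\cS),\]
and it is natural in $U$. By Corollary~\ref{cor:relative}, the colimit of these groups over $U$ is $H^{i+1}(X,Z;\pi_i\cS)$. This group is zero, because $i+1>2n-3\geq\cd(X,Z)$. So the obstruction vanishes after we shrink $U$.

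Let $d=\dim X$. After finitely many steps, the class of $f$ in $[U\sm Z,\tau_{\leq d}\cS]$ extends to $X\sm Z$. Both schemes have dimension at most $d$, so by (F3) the class of $f$ in $[U\sm Z,\cS]$ extends as well. Proposition~\ref{prop:patching} shows that $\omega$ lifts.

(iii) For $j=1$, the groups \eqref{eq:layers} have degree at least $n$, so they vanish for the pair $(X,Z)$. Since $n-1\leq 2n-3$, part (ii) applies to every framing.

(iv) The higher cohomology of $\A^d$ vanishes, so $h^0(\A^d)=h^1(\A^d)=0$ by \eqref{eq:layers}. Hence
\[\G(\A^d,Z)\cong h^0(Z)=[Z,\tau_{\leq2n-4}\cS].\]
For $i>2n-4$, the groups $H^i(Z,\pi_i\cS)$ and $H^{i+1}(Z,\pi_i\cS)$ vanish. By (F3), the map $[Z,\cS]\to[Z,\tau_{\leq2n-4}\cS]$ is therefore bijective. We conclude by Lemma~\ref{lem:paths}(c).
\end{proof}

\subsection{Subvarieties of affine space}\label{subsec:affine}

\begin{proof}[Proof of Theorem~\ref{thm:cd}]
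For $i\geq2$ we have $H^i(\A^d,Z;M)\cong H^{i-1}(Z,M)$. So $\cd(\A^d,Z)\leq n-1$, and Theorem~\ref{thm:obstruction}(iii) applies.
\end{proof}

Codimensions one and two are covered by a classical argument, which we recall.

\begin{lem}\label{lem:low}
Let $I$ be an ideal in a noetherian ring $A$ such that $I/I^2$ is free of rank $n\in\{1,2\}$ over $A/I$. Then $I$ is a quotient of a projective module $P$ of rank $n$ such that $P/IP$ is free.
\end{lem}

\begin{proof}
Let $f\in I^{\oplus n}$ reduce to a basis, and choose $s\in I$ with $(1-s)I\subset(f)$. Over $A_{1-s}$, the row $f$ maps $A_{1-s}^n$ onto $I_{1-s}$. Over $A_s$, the row $(1,0,\dots,0)$ maps $A_s^n$ onto $I_s=A_s$. Over $A_{s(1-s)}$ the row $f$ is unimodular of length at most two, so it is the first row of an invertible matrix. Gluing by this matrix gives a surjection $P\to I$. Finally, $P/IP\to I/I^2$ is a surjection of projective modules of equal rank, and hence an isomorphism.
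\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In both cases every vector bundle on $Z$ is trivial. For $\Gm^a\times\A^b$ this is Swan's theorem \cite{Swan}. For $\A^1$-contractible $Z$ it follows from the $\A^1$-homotopy classification of vector bundles on smooth affine schemes \cite{AHW1}. So $Z$ admits a framing. If the codimension is one or two, we apply Lemma~\ref{lem:low} and the Quillen--Suslin theorem.

In higher codimension, Theorem~\ref{thm:cd} reduces us to checking that $\cd(Z)=0$. This is clear if $Z$ is $\A^1$-contractible. For $\Gm^a\times\A^b$ it follows by induction from the isomorphism
\[H^i(V\times\Gm,M)\cong H^i(V,M)\oplus H^i(V,M_{-1}),\]
where the contraction $M_{-1}$ is again strictly $\A^1$-invariant \cite[Chapter 5]{Mor}.
\end{proof}

The next example is a variant of the examples of non-liftable generators in the erratum to \cite{Man}. It shows that $\lambda$ can be nonzero, and that $n-2$ cannot be replaced by $n-1$ in the first assertion of Theorem~\ref{thm:cd}.

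\begin{example}\label{ex:sharp}
Let $n\geq3$ and $q=1-\sum_{i=1}^nx_iy_i$. Let $Z\subset\A^{3n-1}$ be defined by $q,w_1,\dots,w_{n-1}$. The map $x\colon Z\to\A^n\sm0$ is an $\A^1$-weak equivalence, so $\cd(Z)=n-1$. By Suslin's theorem \cite{Sus}, the row $a=(x_1^{(n-1)!},x_2,\dots,x_n)$ is the first row of a matrix $\sigma\in\GL_n(\cO(Z))$.

Suppose that the framing $\omega=(q,w_1,\dots,w_{n-1})\sigma$ lifts to a generating row $F$. Setting $w=0$ gives $F(x,y,0)=q\tilde a$, where $\tilde a$ is a unimodular row on $\A^{2n}$ which restricts to $a$ on $Z$. So $a\colon Z\to\A^n\sm0$ is $\A^1$-homotopic to a constant map. This is impossible, because $a$ sends a generator of $H^{n-1}(\A^n\sm0,\mathbf K^M_n)\cong\mathbb Z$ to $(n-1)!$ times a generator. Thus $\omega$ does not lift, and $\lambda(\omega)\neq0$ by Theorem~\ref{thm:obstruction}(ii).
\end{example}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main}

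Write $x=(x_1,\dots,x_d)$, $y=(y_1,\dots,y_m)$ and $n=d-m$. Since $R[y]$ is smooth over $R$, the module $I/I^2$ is projective of rank $n$. When $R$ is a field it is free, by the Quillen--Suslin theorem. So it suffices to prove the second assertion.

Let $k$ be the prime field contained in $R$. By Popescu's theorem \cite{Pop}, $R$ is a filtered colimit of smooth $k$-algebras $R_\alpha$. For large $\alpha$, our surjection descends to a surjection $R_\alpha[x]\to R_\alpha[y]$, with kernel $I_\alpha$ say. As $R_\alpha[y]$ is flat over $R_\alpha$, we have $I=I_\alpha\otimes_{R_\alpha}R$, and $I/I^2$ is the base change of $I_\alpha/I_\alpha^2$. After increasing $\alpha$, the latter module is free. We may therefore assume that $R$ is smooth over the perfect field $k$.

Let $X=\Spec R[x]$ and $Z=\Spec R[y]$. If $n=0$, then $I=0$. Suppose that $n$ is $1$ or $2$, and let $P$ be the module given by Lemma~\ref{lem:low}. By (F5), it is pulled back from $\Spec R$. Its restriction to $Z$ is free, and $Z\to\Spec R$ has a section. So $P$ is free, and $I$ is generated by $n$ elements.

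Finally, suppose that $n\geq3$. The inclusion $Z\to X$ is a morphism over $\Spec R$, and both projections to $\Spec R$ induce isomorphisms on $H^*(-,M)$. Hence $H^i(X,Z;M)=0$ for all $i$ and all $M$. By Theorem~\ref{thm:obstruction}(iii), every basis of $I/I^2$ lifts to $n$ generators of $I$.\qed

\medskip

We end with some questions suggested by the proof.

\begin{prob}
\begin{enumerate}
\item Let $E$ be a vector bundle on $X$ extending the normal bundle of $Z$. Does the fiberwise version of Proposition~\ref{prop:loop} give a complete obstruction, in the same range, to realizing $Z$ as the zero scheme of a section of $E$?
\item For $Z\subset\A^d$ with $\cd(Z)\leq2n-4$, is there an explicit formula for the unimodular row $\lambda(\omega)$?
\item In Theorem~\ref{thm:main}, how large must the degrees of the $d-m$ equations be, in terms of the degrees of the polynomials defining the embedding?
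\end{enumerate}
\end{prob}

\end{document}
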